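\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\epsilon}
\newcommand{\lsim}{\lessapprox}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\begin{document}

\title{Diagonal cubic forms and quadratic characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that $x_1^3+\dots+x_6^3=0$ has $O_\epsilon(X^{10/3+\epsilon})$ solutions in integers $\abs{x_i}\le X$. This improves Hua's exponent $7/2$.
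More generally, we save a power of $X$ over the classical error term for diagonal cubic forms in $m\ge 5$ variables.
For $m\ge 13$ our error term is smaller than the one that Wang obtained from a large sieve hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F(\bm{x})=F_1x_1^3+\dots+F_mx_m^3$ is a fixed form in $m\ge 5$ variables with nonzero integer coefficients, and
\[
N_F(X):=\#\{\bm{x}\in\ZZ^m\cap[-X,X]^m: F(\bm{x})=0\}.
\]
For the sum of six cubes we write simply $N(X)$.
The trivial solutions show that $N(X)\gg X^3$, and it is conjectured that
\begin{equation}\label{conj}
N(X)\ll_\eps X^{3+\eps}.
\end{equation}
Hooley \cite{Ho86,Ho97} and Heath-Brown \cite{HB98} derived \eqref{conj} from standard conjectures on certain Hasse--Weil $L$-functions, including the Riemann hypothesis.
Wang \cite[Theorem~1.1]{Wa} replaced these by an unproved large sieve inequality for the coefficients of the same $L$-functions, and deduced
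\begin{equation}\label{wang}
N_F(X)\ll_\eps X^{3(m-2)/4+\eps}\qquad(m=5,6).
\end{equation}

With no hypothesis, Hua's lemma \cite{Hu} gives $N_F(X)\ll_\eps X^{3m/4-1+\eps}$ for $m\le 8$, and so $N(X)\ll_\eps X^{7/2+\eps}$.
The improvements that we know of in the literature are logarithmic: after \cite{Va86} and later refinements, Vaughan \cite[Theorem~1.2]{Va21} has $N(X)\ll_\eps X^{7/2}(\log X)^{\eps-5/2}$.
Exponents just below $13/4$ are known when four of the six variables are restricted to smooth numbers \cite{Wo}, but these do not bound $N(X)$.

Our main result is an unconditional counterpart of \eqref{wang}.

\begin{theorem}\label{thm:main}
Let $m\in\{5,6,7\}$. Then for all $X\ge 1$ and $\eps>0$,
\[
N_F(X)\ll_\eps X^{2(m-1)/3+\eps}.
\]
In particular, $N(X)\ll_\eps X^{10/3+\eps}$.
\end{theorem}

For $m=6$ this covers one third of the distance from Hua's exponent to \eqref{conj}.
We do not prove \eqref{conj} or \eqref{wang}; see Remark~\ref{rem:limit}.
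For $m=7$ the exponent $4$ is the expected one.

Theorem~\ref{thm:main} is a case of Theorem~\ref{thm:general}, which applies to every $m\ge 5$.
That theorem gives an asymptotic formula with a power saving once $m\ge 8$.
For $m\ge 13$ it removes the hypothesis from Wang's general result \cite[Theorem~2.7]{Wa}, and lowers its exponent as well.

\subsection*{Conventions}

Put $e(t):=e^{2\pi it}$ and $\TT:=\RR/\ZZ$, and let $\norm{t}$ be the distance from $t$ to $\ZZ$.
The letters $p,\ell$ denote primes.
A star on a sum restricts it to reduced residues, and a bar denotes a modular inverse.
The notation $a\mid b^\infty$ means that every prime factor of $a$ divides $b$.
We count $0$ as a square.

We fix $\delta\in(0,10^{-3}]$.
Implied constants may depend on $\delta$, on $F$, and on the weight $w$ below, and in proofs $X$ is large in terms of these.
We write $A\lsim B$ for $A\ll X^{O(\delta)}B$, where the constant in $O(\delta)$ depends at most on $m$.

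\section{Framework and results}\label{sec:framework}

For $Z\ge 1$ and $\alpha\in\TT$, define the height
\[
\hgt_Z(\alpha):=\min_{q\ge 1}\,\bigl(q+Z^2\norm{q\alpha}\bigr).
\]
Dirichlet's theorem gives $\hgt_Z(\alpha)\le 2Z$.
If $q$ attains the minimum and $a$ is an integer nearest to $q\alpha$, then $\gcd(a,q)=1$.
Our minor arcs are
\[
\minor:=\{\alpha\in\TT: R(\alpha)>X^{1-2\delta}\},\qquad\text{where } R:=\hgt_{X^{3/2}}.
\]
We use Weyl sums with a Gaussian weight, namely
\[
f_\xi(\alpha):=\sum_{x\in\ZZ}e^{-\pi x^2/X^2}\,e(\alpha x^3+\xi x/X)\qquad(\xi\in\RR).
\]

\subsection*{Results}

Let $\kappa\colon[4,\infty)\to\RR$ be the continuous function with
\begin{equation}\label{kappa}
\kappa(4k):=3k-1-\frac{6(k-1)}{7k+4}\qquad(k=1,2,3,4)
\end{equation}
that is linear between these four points and has slope $3/4$ on $[16,\infty)$.
Thus $\kappa(m)=2(m-1)/3$ for $m\le 8$, and $\kappa(m)=3m/4-25/16$ for $m\ge 16$.
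All slopes of $\kappa$ lie in $[2/3,3/4]$.

Fix $w\in C_c^\infty(\RR^m)$, and let $N_{F,w}(X)$ be the sum of $w(\bm{x}/X)$ over the zeros $\bm{x}\in\ZZ^m$ of $F$.

\begin{theorem}\label{thm:general}
There is a constant $\mathfrak{c}(F,w)$ such that for all $X\ge 1$ and $\eps>0$,
\[
N_{F,w}(X)=\mathfrak{c}(F,w)X^{m-3}+O_\eps(X^{\kappa(m)+\eps}).
\]
For $m\ge 8$, this constant is the product of the singular series and the singular integral.
\end{theorem}

The table compares the exponents of the error terms.
Since $\kappa$ has slope at most $3/4$, it shows that $\kappa(m)<3(m-2)/4$ for all $m\ge 13$.
\[
\begin{array}{l|ccccccc}
m&5&6&7&8&12&13&16\\ \hline
\text{Hua and Weyl}&2.75&3.5&4.25&5&8&8.75&11\\
\text{Theorem~\ref{thm:general}}&8/3&10/3&4&14/3&7.52&8.249375&10.4375\\
\text{Wang (conditional)}&2.25&3&3.75&4.5&7.5&8.25&10.5
\end{array}
\]
Theorem~\ref{thm:general} rests on the following mean values.

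\begin{theorem}\label{thm:moment}
Let $k\in\{2,3,4\}$. Then uniformly for $\abs{\xi}\le X^\delta$,
\[
\int_{\minor}\abs{f_\xi(\alpha)}^{4k}\,d\alpha\lsim X^{\kappa(4k)}.
\]
\end{theorem}

For $k=2$ this is an eighth moment with exponent $14/3$, where Hua's lemma has $5$.

\subsection*{Proof framework}

From now on fix $k\in\{2,3,4\}$, and put
\begin{equation}\label{params}
P:=X^{6/(7k+4)},\qquad H:=X^{1+\delta}/P,\qquad Q:=XP^{1/2},\qquad U:=X^{3/2}P^{-1/2}.
\end{equation}
Note that
\begin{equation}\label{relations}
P^{7k/4+1}=X^{3/2},\qquad P^{k+1}\le X,\qquad PX\le X^{4/3}\le U.
\end{equation}
Let $\mathcal{P}$ be the set of primes in $(P,2P]$.
The proof of Theorem~\ref{thm:moment} has three steps.

First, Cauchy's inequality bounds $\abs{f_\xi(\alpha)}^2$ by a sum over pairs of integers with difference $2pg$, where $p\in\mathcal{P}$ and $\abs{g}\le H$.
For fixed $g$, the sum over $p$ is a combination $\Psi_g$ of theta functions, evaluated at $2g\alpha$.
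Averaging a differenced sum over its modulus is familiar from Vaughan's work \cite{Va86,Va89}.
Ding, Li, Liu, Sun and Zhao \cite[\S4.3]{DLLSZ} use this same form of Cauchy's inequality, with small $P$, to give the difference a prime factor.

Second, dilates of functions of mean zero are almost orthogonal, by the divisor bound.
We apply this to truncations of the $\abs{\Psi_g}$.
Hence $\sum_g\abs{\Psi_g(2g\alpha)}$ is large much less often than a single term is.

Third, we show that $\Psi_g$ has square-root size $(PX)^{1/2}$ in $2k$th mean, away from rationals of small height.
(A fourth moment of similar sums, with no average over $g$, is treated by the Kuznetsov formula in \cite{DLLSZ}.)
The average over $g$ supplies one more theta function, so we meet quadratic forms in an \emph{odd} number $2k+1$ of variables.
Kloosterman's method, with a further average over the modulus as in \cite{HB96}, then leads to quadratic Dirichlet $L$-functions.
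These take the place of the Hasse--Weil $L$-functions in \cite{Wa}, and the mean value that we need for them is a theorem of Heath-Brown.

\subsection*{Quoted estimates}

The following are used without proof. Here $Y\ge 1$ and $\eps>0$.
\begin{enumerate}
\item[(A)] (\cite[Theorem~2]{HB95}.) For fixed $\sigma\in[1/2,1)$ and all $t\in\RR$,
\[
\sum_\chi\abs{L(\sigma+it,\chi)}^4\ll_{\sigma,\eps}\bigl(Y(1+\abs{t})\bigr)^{1+\eps},
\]
where $\chi$ runs over the primitive quadratic characters of conductor at most $Y$.

\item[(B)] (Hua; \cite[Lemma~2.5]{Va97}.) The fourth and eighth moments over $\TT$ of $\sum_{1\le x\le Y}e(\alpha x^3)$ are $O_\eps(Y^{2+\eps})$ and $O_\eps(Y^{5+\eps})$. So the $2k$th moment is $O_\eps(Y^{k+1+\eps})$ for $k\in\{2,3,4\}$.

\item[(C)] (\cite[Theorems~4.1 and~4.2]{Va97}.) If $\gcd(a,q)=1$, then $\sum_{x\bmod q}e(ax^3/q)\ll q^{2/3}$, and
\[
\sum_{1\le x\le Y}e\bigl((a/q+z)x^3\bigr)\ll_\eps q^{-1/3}\min(Y,\abs{z}^{-1/3})+q^{1/2+\eps}(1+Y^3\abs{z})^{1/2}.
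\]

\item[(D)] (See \cite[Lemma~3.5]{VW}.) For nonzero integers $a,n$, the equation $x^2-ay^2=n$ has $O_\eps(\abs{anY}^\eps)$ integer solutions with $\abs{x},\abs{y}\le Y$.

\item[(E)] (See \cite[Lemmas~3.2 and~3.3]{Wa}.) For an integer $a\ne 0$, there are $O_\eps(\abs{aY}^\eps)$ positive integers $n\le Y$ with $n\mid a^\infty$. The sum of $n^{-1/2}$ over square-full $n\le Y$ is $O_\eps(Y^\eps)$.
\end{enumerate}
The terms of $f_\xi$ with $\abs{x}>X^{1+\delta}$ are negligible.
So for $\abs{\xi}\le X^\delta$, (B) with orthogonality and (C) with partial summation give
\begin{equation}\label{classical}
\int_\TT\abs{f_\xi}^4\lsim X^2,\qquad
f_\xi(\alpha)\lsim XR(\alpha)^{-1/3}+R(\alpha)^{1/2}.
\end{equation}

The first two steps are carried out in \S\ref{sec:theta}, and the third in \S\S\ref{sec:kloosterman}--\ref{sec:characters}.
The three theorems are deduced in \S\ref{sec:finish}.

\section{A conversion to theta functions}\label{sec:theta}

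For $Y>0$, and integers $a,c$ and $q\ge 1$, let
\[
\theta_Y(\beta):=\sum_{y\in\ZZ}e^{-2\pi y^2/Y^2}e(\beta y^2),\qquad
G(a,c;q):=\sum_{y\bmod q}e\Bigl(\frac{ay^2+cy}{q}\Bigr).
\]
We recall the standard facts that
\begin{equation}\label{gauss-bound}
\abs{G(a,c;q)}\le(2q\gcd(a,q))^{1/2},\qquad G(a,c;q)=0\ \text{ unless }\gcd(a,q)\mid c.
\end{equation}

\begin{lemma}\label{lem:poisson}
Let $A,b\in\ZZ$, $q\ge1$ and $u\in\RR$. Then
\begin{equation}\label{poisson}
\theta_Y\Bigl(A\Bigl(\frac bq+\frac u{q^2}\Bigr)\Bigr)=\sum_{c\in\ZZ}G(Ab,c;q)\,W_c(q),
\end{equation}
where $W_c(x):=(2\eta)^{-1/2}\exp(-\pi c^2/(2\eta))$ with $\eta:=x^2/Y^2-iAu$.
Let $N>0$ and put $\sigma:=N+Y^2\abs{Au}/N$.
Then for $x\in[N/2,3N]$ and $j\ge 0$,
\begin{equation}\label{weight}
N^jW_c^{(j)}(x)\ll_j Y(N\sigma)^{-1/2}\exp(-\gamma c^2Y^2/\sigma^2),
\end{equation}
where $\gamma>0$ is an absolute constant.
\end{lemma}

\begin{proof}
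The left side of \eqref{poisson} is $\sum_y e(Aby^2/q)\exp(-2\pi\eta y^2/q^2)$, with $\eta$ taken at $x=q$.
Poisson summation modulo $q$ gives \eqref{poisson}.

Let $x$ be complex and within $N/10$ of $[N/2,3N]$.
Then $\Re(x^2)\asymp\abs{x}^2\asymp N^2$, so
\[
\Re\eta\asymp N^2/Y^2,\qquad
\abs{\eta}\asymp N^2/Y^2+\abs{Au}=N\sigma/Y^2,\qquad
\Re(1/\eta)\asymp Y^2/\sigma^2.
\]
Thus $W_c$ is holomorphic in this region and satisfies \eqref{weight} there for $j=0$.
Cauchy's integral formula gives the other cases.
\end{proof}

The scaling $u/q^2$ matters: it is the reason that $W_c(q)$ does not oscillate in $q$.

For $\beta\in\TT$, let $q(\beta)$ be the least $q$ attaining $\hgt_Q(\beta)$.
With $q=q(\beta)$ we may write
\begin{equation}\label{coordinates}
\beta=\frac bq+\frac u{q^2},\qquad\gcd(b,q)=1,\qquad\hgt_Q(\beta)=q+\frac{Q^2\abs{u}}{q}.
\end{equation}
Apply Lemma~\ref{lem:poisson} with $(Y,A,N)=(X,3p,q)$, where $p\in\mathcal{P}$.
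Then $\sigma\asymp\hgt_Q(\beta)$.
By \eqref{gauss-bound}, only multiples $c$ of $\gcd(p,q)$ contribute, and we get
\begin{equation}\label{theta-bound}
\theta_X(3p\beta)\ll\gcd(p,q(\beta))^{1/2}X\hgt_Q(\beta)^{-1/2}+\hgt_Q(\beta)^{1/2}.
\end{equation}
For $g\in\ZZ$ and $t\in\RR$, define
\begin{equation}\label{Psi}
\Psi_{g,t}(\beta):=\bm{1}_{\hgt_Q(\beta)>X}\sum_{p\in\mathcal{P}:\,p\nmid q(\beta)}p^{it}e(\beta g^2p^3)\,\theta_X(3p\beta),
\end{equation}
and put $\Phi_t(\alpha):=\sum_{1\le g\le H}\abs{\Psi_{g,t}(2g\alpha)}$.

\begin{proposition}\label{prop:pointwise}
For $\alpha\in\minor$ and $\abs{\xi}\le X^\delta$, we have
\[
\abs{f_\xi(\alpha)}^2\lsim U+\int_\RR\Phi_t(\alpha)\,\frac{dt}{1+t^2}.
\]
\end{proposition}

\begin{proof}
If $R(\alpha)\le X^{4/3}$, then \eqref{classical} gives $\abs{f_\xi(\alpha)}^2\lsim X^{4/3}\le U$.
So assume $R(\alpha)>X^{4/3}$.

Let $p\in\mathcal{P}$. Split $f_\xi$ into residue classes modulo $2p$ and apply Cauchy's inequality.
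The pairs of integers in a common class are the pairs $y\pm pg$ with $y,g\in\ZZ$, and
\[
(y+pg)^3-(y-pg)^3=2g\,(3py^2+g^2p^3).
\]
Writing $\omega(x):=e^{-2\pi x^2}e(2\xi x)$ and $\beta_g:=2g\alpha$, we find that
\begin{equation}\label{difference}
\frac{\abs{f_\xi(\alpha)}^2}{2p}\le\sum_{g\in\ZZ}\omega(pg/X)\,e(\beta_g g^2p^3)\,\theta_X(3p\beta_g).
\end{equation}
The terms with $g=0$ or $\abs{g}>H$ contribute $O(X)$, and the terms $\pm g$ are conjugate.

Next we separate $p$ from $g$ in the weight.
Multiply $v\mapsto\omega(e^v)$ by a smooth cutoff with bounded derivatives that equals $1$ for $v\ge-\log X$ and $0$ for $v\le-1-\log X$.
The product and its second derivative have $L^1$ norm $\lsim 1$.
By Fourier inversion, $\omega(x)=\int_\RR\tilde\omega(t)x^{it}\,dt$ for $x\ge 1/X$, where $\tilde\omega(t)\lsim(1+t^2)^{-1}$.
Sum \eqref{difference} over $p$. Since $\sum_{p\in\mathcal{P}}1/p\gg1/\log X$, we obtain
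\begin{equation}\label{separated}
\abs{f_\xi(\alpha)}^2\lsim PX+\int_\RR\,\sum_{1\le g\le H}\,\Bigl\lvert\sum_{p\in\mathcal{P}}p^{it}e(\beta_g g^2p^3)\,\theta_X(3p\beta_g)\Bigr\rvert\,\frac{dt}{1+t^2}.
\end{equation}
Here $PX\le U$. It remains to bound the terms of \eqref{separated} that \eqref{Psi} omits.
Note that only $O(1)$ primes of $\mathcal{P}$ divide $q(\beta_g)$.

If $\hgt_Q(\beta_g)>X$, then these primes contribute $O((PX)^{1/2})$, by \eqref{theta-bound}.
The total over such $g$ is $\ll H(PX)^{1/2}\lsim U$.

Now let $1\le Z\le X$, and consider the $g$ with $Z/2<\hgt_Q(\beta_g)\le Z$.
For each of them, the whole sum over $p$ is $O(PXZ^{-1/2})$, by \eqref{theta-bound}.
The integer $n=2g\,q(\beta_g)$ satisfies
\[
1\le n\le 2HZ,\qquad X^3\norm{n\alpha}\le X^3Z/Q^2\le HZ.
\]
The lattice $\{(n,X^3(n\alpha-a)):n,a\in\ZZ\}$ has determinant $X^3$, and its nonzero vectors have length $\gg R(\alpha)>X^{4/3}$.
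So it has $O(HZX^{-4/3}+H^2Z^2X^{-3})$ nonzero points in $[-2HZ,2HZ]^2$.
Each $n$ arises from $\lsim1$ values of $g$.
Hence these $g$ contribute
\[
\lsim PXZ^{-1/2}\bigl(HZX^{-4/3}+H^2Z^2X^{-3}\bigr)\lsim X^{7/6}+X^{3/2}/P\ll U.
\]
Summing over $Z=X/2^j$ completes the proof.
\end{proof}

The next lemma gains a factor $H$ over H\"older's inequality.

\begin{lemma}\label{lem:dilates}
Let $K\ge1$. For $1\le g\le H$, let $\psi_g\colon\TT\to[0,\infty)$ have supremum and total variation at most $X^{O(1)}$.
Suppose that $\sum_g\int_\TT\psi_g^{2k}\le HK^{2k}$, and put $\Phi(\alpha):=\sum_g\psi_g(2g\alpha)$. Then
\[
\int_{\{\Phi>3HK\}}\Phi^{2k}\lsim H^{2k-1}K^{2k}.
\]
\end{lemma}

\begin{proof}
Let $K\le V\le X^{O(1)}$, and put $\phi_g:=\max(\psi_g-V,0)$. Then
\[
\sum_g\int_\TT\phi_g\le V^{1-2k}HK^{2k}\le HV,\qquad
\sum_g\int_\TT\phi_g^2\le V^{2-2k}HK^{2k}.
\]
Let $E(\alpha):=\sum_g\bigl(\phi_g(2g\alpha)-\int_\TT\phi_g\bigr)$.
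If $\Phi(\alpha)>3HV$, then $E(\alpha)>HV$.
By Parseval's identity,
\[
\int_\TT E^2=\sum_{n\ne0}\,\Bigl\lvert\sum_{g\le H:\,g\mid n}\widehat{\phi_g}(n/g)\Bigr\rvert^2.
\]
The bound on the variation gives $\widehat{\phi_g}(n)\ll X^{O(1)}/\abs{n}$.
So for a large enough constant $A$, the terms with $\abs{n}>X^A$ contribute at most $V^{2-2k}$.
For the other terms we use Cauchy's inequality and the divisor bound.
This gives $\int_\TT E^2\lsim V^{2-2k}HK^{2k}$.
Therefore the set $\{\Phi>3HV\}$ has measure $\lsim H^{-1}(K/V)^{2k}$.
Multiply by $(6HV)^{2k}$, and sum over the $O(\log X)$ values $V=2^jK$, $j\ge0$, for which this set is nonempty.
\end{proof}

\section{Kloosterman method ingredients}\label{sec:kloosterman}

This section and the next two prove the following estimate.

\begin{theorem}\label{thm:theta}
Uniformly for $t\in\RR$, we have
\[
\mathcal{M}:=\sum_{1\le g\le H}\int_\TT\abs{\Psi_{g,t}(\beta)}^{2k}\,d\beta\lsim H(PX)^k.
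\]
\end{theorem}

Write each $\beta$ with $\hgt_Q(\beta)>X$ as in \eqref{coordinates}.
Choose powers of two $N,\rho$ with $N\le q<2N$ and $\rho X<\hgt_Q(\beta)\le2\rho X$. Then
\begin{equation}\label{ranges}
1\le\rho\le2P^{1/2},\qquad 1\le N\le2\rho X,\qquad \tfrac12\rho X\le N+Q^2\abs{u}/N\le4\rho X.
\end{equation}
In particular $\abs{u}\le4\rho N/(PX)$. Also $d\beta=du/q^2$.
Fix a smooth function $\varpi\ge0$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.
By positivity,
\begin{equation}\label{M-to-Sigma}
\mathcal{M}\lsim\sup_{N,\rho,u}\frac{\rho}{NPX}\,\Sigma_0,
\end{equation}
where the supremum is over \eqref{ranges}, and where, with $\beta=b/q+u/q^2$,
\[
\Sigma_0:=\sum_{q\ge1}\varpi(q/N)\sideset{}{^*}\sum_{b\bmod q}\,\sum_{g\in\ZZ}e^{-2\pi g^2/H^2}\,\Bigl\lvert\sum_{p\in\mathcal{P}:\,p\nmid q}p^{it}e(\beta g^2p^3)\,\theta_X(3p\beta)\Bigr\rvert^{2k}.
\]
Until the end of \S\ref{sec:characters}, we fix $N,\rho,u$ satisfying \eqref{ranges}.

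Let $\upsilon_i:=1$ for $1\le i\le k$, and $\upsilon_i:=-1$ for $k<i\le2k$.
To $\bm{p}\in\mathcal{P}^{2k}$, $\bm{c}\in\ZZ^{2k}$ and $c_0\in\ZZ$ we attach the integers
\begin{equation}\label{BCD}
\Pi:=\prod_{i=1}^{2k}p_i,\qquad
C:=\sum_{i=1}^{2k}\upsilon_ip_i^3,\qquad
B:=\sum_{i=1}^{2k}\upsilon_ic_i^2\,\frac{\Pi}{p_i},\qquad
D:=9\Pi c_0^2+3BC.
\end{equation}
Expanding the $2k$th power and summing over $g$ gives
\begin{equation}\label{expanded}
\Sigma_0\le\sum_{\bm{p}}\,\Bigl\lvert\sum_{\gcd(q,\Pi)=1}\varpi(q/N)\sideset{}{^*}\sum_{b\bmod q}\theta_H(C\beta)\prod_{i=1}^{2k}\theta_X(3\upsilon_ip_i\beta)\Bigr\rvert.
\end{equation}
We will apply Lemma~\ref{lem:poisson} to each theta function here, except for $\theta_H(C\beta)$ when $C=0$.
The resulting complete sums are
\[
S(q):=\sideset{}{^*}\sum_{b\bmod q}\,\prod_{i=1}^{2k}G(3\upsilon_ip_ib,c_i;q)\times
\begin{cases}1&\text{if }C=0,\\ G(Cb,c_0;q)&\text{if }C\ne0.\end{cases}
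\]
From now on, $\bm{p}$ ranges over $\mathcal{P}^{2k}$, and $\bm{c},c_0$ are always restricted by
\begin{equation}\label{box}
\abs{c_i}\le X^\delta\rho\quad(1\le i\le2k),\qquad\abs{c_0}\le X^{3\delta}P\rho.
\end{equation}
In this range,
\begin{equation}\label{D-size}
D\lsim P^{2k+2}\rho^2\ll P^{2k+3}.
\end{equation}

For a non-square integer $D$, let $\chi_D$ be the primitive character of $\QQ(\sqrt D)$, and put
\[
\mathcal{L}(D):=\int_\RR\abs{L(\tfrac12+\delta+i\tau,\chi_D)}\,\frac{d\tau}{(1+\abs{\tau})^3}.
\]
If $D=D_0n^2$ with $D_0$ square-free, then $\chi_D$ has conductor at most $4\abs{D_0}$ and determines $D_0$.
Applying H\"older's inequality and (A) for each $n$, and summing over $n$, we get
\begin{equation}\label{L-moment}
\sum_{\abs{D}\le Y:\,D\text{ non-square}}\mathcal{L}(D)^4\ll Y^{1+\delta}.
\end{equation}

\begin{lemma}\label{lem:moduli}
Let $W$ be smooth and supported in $[N/2,3N]$, with $N^jW^{(j)}\ll_j1$ for all $j\ge0$.
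Put $T:=\sum_{\gcd(q,\Pi)=1}W(q)S(q)$.
\begin{enumerate}
\item In all cases, $T\lsim N^{k+2}$.
\item If $C=0$ and $B\ne0$, then $T\lsim N^{k+1}$.
\item If $C\ne0$ and $D$ is not a square, then $T\lsim N^{k+3/2}\gcd(C,c_0)^{1/2}\mathcal{L}(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All moduli in this proof are coprime to $\Pi$.
For coprime $q_1,q_2$ we have $G(a,c;q_1q_2)=G(aq_2,c;q_1)G(aq_1,c;q_2)$, so $S$ is multiplicative.
For $\gcd(2a,q)=1$ we have
\[
G(a,c;q)=\varepsilon_qq^{1/2}\leg aq e(-\overline{4a}\,c^2/q),
\]
where $\varepsilon_q$ is $1$ or $i$ according as $q\equiv1$ or $3\bmod4$.
So if $\gcd(q,6b)=1$, then
\begin{equation}\label{product}
\prod_{i=1}^{2k}G(3\upsilon_ip_ib,c_i;q)=q^k\leg\Pi q e(-\overline{12\Pi b}\,B/q).
\end{equation}

\emph{Case 1: $C=0$.}
By \eqref{gauss-bound}, $S(q)\ll q^{k+1}$, which gives (1).
Suppose $B\ne0$, and write $q=q_0q_1$ with $q_0\mid(6B)^\infty$ and $\gcd(q_1,6B)=1$.
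Summing \eqref{product} over $b$ gives a Ramanujan sum, so $\abs{S(q_1)}\le q_1^k$.
Thus each $q_0$ contributes $\ll q_0^{k+1}(N/q_0)^{k+1}$ to $T$, and (2) follows from (E).

\emph{Case 2: $C\ne0$.}
By \eqref{gauss-bound},
\begin{equation}\label{S-trivial}
S(q)\ll q^{k+3/2}\gcd(C,c_0,q)^{1/2}.
\end{equation}
If $\gcd(q,6C)=1$, then \eqref{product} gives
\[
S(q)=\varepsilon_qq^{k+1/2}\sideset{}{^*}\sum_{b\bmod q}\leg{\Pi Cb}q e(-\overline{36\Pi Cb}\,D/q)
=\varepsilon_qq^{k+1/2}\sideset{}{^*}\sum_{b\bmod q}\leg{-b}q e(bD/q).
\]
Hence for primes $\ell\nmid6C\Pi$,
\begin{equation}\label{S-prime}
S(\ell)=\ell^{k+1}\leg D\ell,\qquad S(\ell^j)=0\quad\text{if }j\ge2\text{ and }\ell\nmid D.
\end{equation}

For (1), write $q=q_0q_1q_2$, where $q_0\mid(6C)^\infty$, and where $q_1$ and $q_2$ are coprime to $6C$ and to each other, with $q_1$ square-free and $q_2$ square-full.
Then $S(q)\ll q_0^{k+2}q_1^{k+1}q_2^{k+3/2}$.
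The sum over $q_1\le3N/(q_0q_2)$ is $O(N^{k+2}q_2^{-1/2})$, and (1) follows from (E).

For (3), write instead $q=q_0q_1$ with $q_0\mid(6CD)^\infty$ and $q_1$ coprime to $M:=6CD\Pi$.
By \eqref{S-prime}, $S(q_1)=\mu(q_1)^2\chi_D(q_1)q_1^{k+1}$. The series
\[
\sum_{\gcd(n,M)=1}\frac{\mu(n)^2\chi_D(n)}{n^s}=\frac{L(s,\chi_D)}{\zeta(2s)}\prod_{\ell\mid M}\frac{1-\chi_D(\ell)\ell^{-s}}{1-\ell^{-2s}}
\]
continues holomorphically to $\Re s>1/2$, and is $\lsim\abs{L(s,\chi_D)}$ for $\Re s\ge1/2+\delta$.
Mellin inversion of $x^{k+1}W(Nx)$, moved to the line $\Re s=1/2+\delta$, therefore gives
\[
\sum_{\gcd(q_1,M)=1}W(q_0q_1)S(q_1)\lsim(N/q_0)^{k+3/2}\mathcal{L}(D).
\]
Multiply by $S(q_0)$, apply \eqref{S-trivial}, and sum over $q_0\le3N$ using (E).
\end{proof}

We now reduce Theorem~\ref{thm:theta} to bounds for the three quantities
\begin{align*}
\Sigma_1&:=\#\{(\bm{p},\bm{c}):C=0\}+\rho X\cdot\#\{(\bm{p},\bm{c}):B=C=0\},\\
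\Sigma_2&:=\#\{(\bm{p},\bm{c},c_0):C\ne0,\ D\text{ a square}\},\\
\Sigma_3&:=\sum_{(\bm{p},\bm{c},c_0):\ C\ne0,\ D\text{ non-square}}\nu(C,c_0)^{1/2}\mathcal{L}(D),
\end{align*}
where
\[
\nu(C,0):=\frac{P^3}{\rho X},\qquad\nu(C,c_0):=\frac PX\cdot\frac{\gcd(C,c_0)}{\abs{c_0}}\quad(c_0\ne0).
\]

\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:theta} holds provided that
\begin{equation}\label{target}
\Sigma_1+\Sigma_2+\Sigma_3\lsim XP^{k+1}\rho^{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:poisson} in \eqref{expanded}.
For the factor $\theta_X(3\upsilon_ip_i\beta)$ we have $\sigma\asymp\rho X$, by \eqref{ranges}.
So the right side of \eqref{weight} is $\ll(X/(N\rho))^{1/2}$, and the terms with $\abs{c_i}>X^\delta\rho$ are negligible.

If $C=0$, we use $\theta_H(0)\ll H$.
If $C\ne0$, then the factor $\theta_H(C\beta)$ has parameter $\sigma_0:=N+H^2\abs{Cu}/N$.
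The right side of \eqref{weight} is $\ll H(N\sigma_0)^{-1/2}$, and the terms with $\abs{c_0}>X^\delta\sigma_0/H$ are negligible.
Since $C\ll P^3$ and $H^2P^3=X^{2\delta}Q^2$, it follows from \eqref{ranges} that
\[
\rho X\abs{C}/P^3\ll\sigma_0\ll\rho X^{1+2\delta}.
\]
So the terms that remain satisfy \eqref{box}.
They also satisfy $\gcd(C,c_0)/\sigma_0\lsim\nu(C,c_0)$: for $c_0=0$ use the last display, and for $c_0\ne0$ use $\sigma_0\ge X^{-\delta}H\abs{c_0}$.

For each remaining term, sum over $q$ by Lemma~\ref{lem:moduli}.
The weight there is the normalized product of $\varpi(q/N)$ and the functions $W_{c_i}(q)$, which is admissible by \eqref{weight}.
The result is $\lsim HX^kN\rho^{-k}$ times
\[
\begin{cases}
1&\text{if }C=0\text{ and }B\ne0,\\
N&\text{if }B=C=0,\\
(N/\sigma_0)^{1/2}&\text{if }C\ne0\text{ and }D\text{ is a square},\\
\nu(C,c_0)^{1/2}\mathcal{L}(D)&\text{otherwise.}
\end{cases}
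\]
As $N\le2\rho X$ and $N\le\sigma_0$, we conclude that $\Sigma_0\lsim HX^kN\rho^{-k}(1+\Sigma_1+\Sigma_2+\Sigma_3)$.
Inserting this and \eqref{target} into \eqref{M-to-Sigma} gives $\mathcal{M}\lsim H(PX)^k$.
\end{proof}

\section{Contribution from degenerate terms}\label{sec:degenerate}

Here we bound $\Sigma_1$ and $\Sigma_2$. We use $\rho\ll P^{1/2}$ freely.
For $1\le i\le2k$, \eqref{BCD} gives
\begin{equation}\label{congruences}
B\equiv\upsilon_i(\Pi/p_i)c_i^2\pmod{p_i},\qquad D\equiv3\upsilon_iC(\Pi/p_i)c_i^2\pmod{p_i}.
\end{equation}
By \eqref{box} we have $\abs{c_i}<p_i/2$, so the class of $c_i^2$ modulo $p_i$ determines $c_i$ up to sign.

\begin{lemma}\label{lem:B=0}
If $\bm{p}$ has exactly $r$ distinct entries, then there are $\lsim\rho^{2k-r}$ vectors $\bm{c}$ with $B=0$.
\end{lemma}

\begin{proof}
The equation $B=0$ says that $\sum_i\upsilon_ic_i^2/p_i=0$.
So each of the $r$ primes $p$ divides $\sum_{i:\,p_i=p}\upsilon_ic_i^2$.
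In each of these $r$ sums, one $c_i$ is determined up to sign by the others.
\end{proof}

\begin{proposition}\label{prop:Sigma1}
We have $\Sigma_1\lsim XP^{k+1}\rho^{k-1}$.
\end{proposition}

\begin{proof}
By (B), there are $\lsim P^{k+1}$ vectors $\bm{p}$ with $C=0$.
So the first term of $\Sigma_1$ is $\lsim P^{k+1}\rho^{2k}$, which suffices because $\rho^{k+1}\ll X$.

It remains to show that $\lsim P^{k+1}\rho^{k-2}$ pairs $(\bm{p},\bm{c})$ have $B=C=0$.
We use Lemma~\ref{lem:B=0}.
For $r\ge k+2$ the bound is immediate.
If $r=k+1$, then some prime occurs only once in $\bm{p}$, and $C=0$ determines it from the rest.
This leaves $\lsim P^k\rho^{k-1}$ pairs.
If $r\le k$, there are $\lsim P^r\rho^{2k-r}\ll P^k\rho^k$ pairs.
Both bounds are $\ll P^{k+1}\rho^{k-2}$.
\end{proof}

\begin{proposition}\label{prop:Sigma2}
We have $\Sigma_2\lsim P^{2k+2}\rho^{k-1}\le XP^{k+1}\rho^{k-1}$.
\end{proposition}

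\begin{proof}
The second inequality holds by \eqref{relations}.
For the first, write $D=n^2$ with $n\ge0$. By \eqref{D-size}, $n\lsim P^{k+1}\rho$.
Call $\bm{p}$ \emph{generic} if $p_i\nmid C\Pi/p_i$ for every $i$.

\emph{Case 1: $\bm{p}$ is generic.}
Then its entries are distinct.
Choose $\bm{p}$ and $c_1,\dots,c_{k+1}$.
By \eqref{congruences}, $n$ lies in one of $O(1)$ classes modulo $p_1\cdots p_{k+1}$, so it has $\lsim\rho$ values.
Then \eqref{congruences} determines the other entries of $\bm{c}$ up to sign, and \eqref{BCD} determines $c_0$ up to sign.
This gives $\lsim P^{2k}\rho^{k+2}$ triples.

\emph{Case 2: $\bm{p}$ is not generic, and $B\ne0$.}
Either two entries of $\bm{p}$ coincide, or $p_i\mid C$ for some $i$.
In the latter case, for any $j\ne i$, the entries other than $p_j$ determine $p_j^3$ modulo $p_i$.
Hence there are $O(P^{2k-1})$ such $\bm{p}$.
Given $\bm{p}$ and $\bm{c}$, the equation $n^2-9\Pi c_0^2=3BC\ne0$ has $\lsim1$ solutions, by (D).
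This gives $\lsim P^{2k-1}\rho^{2k}$ triples.

\emph{Case 3: $B=0$.}
By Lemma~\ref{lem:B=0} there are $\lsim\max_rP^r\rho^{2k-r}\ll P^{2k}$ pairs $(\bm{p},\bm{c})$, and so $\lsim P^{2k+1}\rho$ triples.

Since $2\le k\le4$, each of the three bounds is $\ll P^{2k+2}\rho^{k-1}$.
\end{proof}

\section{Contribution from non-principal characters}\label{sec:characters}

To apply \eqref{L-moment} to $\Sigma_3$, we must bound how often a given value of $D$ occurs.

\begin{lemma}\label{lem:multiplicity}
Each nonzero value of $D$ arises from $\lsim P^{2k-1/2}$ triples $(\bm{p},\bm{c},c_0)$.
Of these, $\lsim P^{2k-2}$ have $c_0=0$.
\end{lemma}

\begin{proof}
Fix $D\ne0$. By \eqref{D-size}, we may assume that $D$ has $O(1)$ prime factors in $\mathcal{P}$ and $\lsim1$ divisors.
Since $\bm{p},\bm{c}$ determine $c_0$ up to sign, it is enough to count pairs $(\bm{p},\bm{c})$.
Each entry of $\bm{c}$ has $\lsim P^{1/2}$ values.
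If $p_i\nmid D$, then $\bm{p}$ determines $c_i$ up to sign, by \eqref{congruences}.

Suppose that $p_i\mid D$ for exactly $j\ge1$ indices $i$.
For these indices, the $p_i$ and $c_i$ can be chosen in $\lsim P^{j/2}$ ways.
The other primes can be chosen in $O(P^{2k-j})$ ways.
This gives $\lsim P^{2k-j/2}\le P^{2k-1/2}$ pairs.

Suppose that no $p_i$ divides $D$.
Choose $c_1$ and all the primes except $p_2$, in $\lsim P^{2k-1/2}$ ways.
The expression $3C(\Pi/p_1)c_1^2-D$ is a polynomial in $p_2$ of degree at most $4$.
Its constant term is $-D$, which is nonzero modulo $p_1$.
By \eqref{congruences}, $p_2$ is one of its roots modulo $p_1$.
So there are $O(1)$ choices for $p_2$, and then $O(1)$ choices for $\bm{c}$.
This proves the first claim.

Now let $c_0=0$. Then $D=3BC$, so at the cost of a factor $\lsim1$ we may fix $B$ and $C$.
If a prime $p_i$ occurs only once in $\bm{p}$, then $\bm{p}$ and $B$ determine $c_i$ up to sign, by \eqref{congruences}.
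If it occurs more than once, then it divides $B$.
Let $j$ be the number of indices of the second kind, so that $j\ne1$.

If $j=0$, we need only count the $\bm{p}$ with the given $C$.
Choosing all but four entries and applying the fourth moment in (B) gives $\lsim P^{2k-2}$.
If $j\ge2$, then the repeated primes and their $c_i$ can be chosen in $\lsim P^{j/2}$ ways.
When $j=2k$, this is at most $P^{2k-2}$.
When $j<2k$, the value of $C$ leaves $O(P^{2k-j-1})$ choices for the other primes, for a total of $\lsim P^{2k-1-j/2}\le P^{2k-2}$.
\end{proof}

\begin{proposition}\label{prop:Sigma3}
We have $\Sigma_3\lsim XP^{k+1}\rho^{k-1}$.
\end{proposition}

\begin{proof}
We treat $c_0\ne0$ and $c_0=0$ separately, using H\"older's inequality in the form
\[
\sum\nu^{1/2}\mathcal{L}(D)\le\Bigl(\sum\nu^{2/3}\Bigr)^{3/4}\Bigl(\sum\mathcal{L}(D)^4\Bigr)^{1/4}.
\]
We bound the last sum by Lemma~\ref{lem:multiplicity}, \eqref{D-size} and \eqref{L-moment}.

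For fixed $C\ne0$, writing $\abs{c_0}=dn$ with $d=\gcd(C,c_0)$ gives
\[
\sum_{c_0\ne0}\Bigl(\frac{\gcd(C,c_0)}{\abs{c_0}}\Bigr)^{2/3}\le2\sum_{d\mid C}\ \sum_{n\le X^{3\delta}P\rho}n^{-2/3}\lsim P^{1/2}.
\]
There are $\lsim(P\rho)^{2k}$ pairs $(\bm{p},\bm{c})$. So the terms with $c_0\ne0$ contribute
\[
\lsim\Bigl(\frac PX\Bigr)^{1/2}\bigl((P\rho)^{2k}P^{1/2}\bigr)^{3/4}\bigl(P^{2k-1/2}P^{2k+3}\bigr)^{1/4}
=X^{-1/2}P^{5k/2+3/2}\rho^{k/2+1}\cdot\rho^{k-1}.
\]
The terms with $c_0=0$ contribute
\[
\lsim\Bigl(\frac{P^3}{\rho X}\Bigr)^{1/2}\bigl((P\rho)^{2k}\bigr)^{3/4}\bigl(P^{2k-2}P^{2k+3}\bigr)^{1/4}
=X^{-1/2}P^{5k/2+7/4}\rho^{k/2+1/2}\cdot\rho^{k-1}.
\]
Since $\rho\ll P^{1/2}$, both are $\ll X^{-1/2}P^{11k/4+2}\rho^{k-1}$.
This equals $XP^{k+1}\rho^{k-1}$, by \eqref{relations}.
\end{proof}

Propositions~\ref{prop:Sigma1}, \ref{prop:Sigma2} and~\ref{prop:Sigma3} give \eqref{target}.
By Proposition~\ref{prop:reduction}, this proves Theorem~\ref{thm:theta}.

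\section{Proof of main results}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
We apply Lemma~\ref{lem:dilates} to $\psi_g=\abs{\Psi_{g,t}}$.
The function $\hgt_Q$ is a minimum of at most $2Q$ piecewise linear functions, each with $O(Q)$ pieces.
So $\TT$ splits into $X^{O(1)}$ intervals and points, on each of which $q(\beta)$ and $\bm{1}_{\hgt_Q(\beta)>X}$ are constant.
Hence $\psi_g$ has supremum and total variation at most $X^{O(1)}$, uniformly in $t$.
By Theorem~\ref{thm:theta}, the lemma applies with some $K\lsim(PX)^{1/2}$ independent of $t$.
Note that $HK\lsim U$ and $U^2/H\le X^2$. Put
\[
\Xi(\alpha):=\int_\RR\Phi_t(\alpha)\,\bm{1}_{\Phi_t(\alpha)>3HK}\,\frac{dt}{1+t^2}.
\]
Lemma~\ref{lem:dilates} and H\"older's inequality in $t$ give $\int_\TT\Xi^{2k}\lsim U^{2k}/H\le X^2U^{2k-2}$.

By Proposition~\ref{prop:pointwise}, $\abs{f_\xi}^2\lsim U+\Xi$ on $\minor$.
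Considering the cases $\Xi\le U$ and $\Xi>U$, we see that $\abs{f_\xi}^{4k}\lsim U^{2k-2}\abs{f_\xi}^4+\Xi^{2k}$ on $\minor$.
So \eqref{classical} gives
\[
\int_\minor\abs{f_\xi}^{4k}\lsim X^2U^{2k-2}=X^{3k-1}P^{1-k}=X^{\kappa(4k)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We have $N_{F,w}(X)=\int_\TT\mathcal{F}$, where
\[
\mathcal{F}(\alpha):=\sum_{\bm{x}\in\ZZ^m}w(\bm{x}/X)\,e(\alpha F(\bm{x})).
\]
Put $Z:=X^{1-\delta}$ and $\mathfrak{M}:=\{\alpha\in\TT:R(\alpha)\le Z\}$.

\emph{The minor arcs.}
Let $\abs{\xi}\le X^\delta$. By \eqref{classical}, $\int_\minor\abs{f_\xi}^4\lsim X^{\kappa(4)}$, and $f_\xi\lsim X^{3/4}$ on $\minor$.
With Theorem~\ref{thm:moment} and H\"older's inequality, these give
\begin{equation}\label{all-moments}
\int_\minor\abs{f_\xi}^m\lsim X^{\kappa(m)}.
\end{equation}
Let $\Omega$ be the Fourier transform of $w(\bm{x})e^{\pi(x_1^2+\dots+x_m^2)}$. It is a Schwartz function, and
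\[
\mathcal{F}(\alpha)=\int_{[-X^\delta,X^\delta]^m}\Omega(\bm{\xi})\prod_{i=1}^mf_{\xi_i}(F_i\alpha)\,d\bm{\xi}+O(1).
\]
If $\alpha\notin\mathfrak{M}$, then $F_i\alpha\in\minor$ for every $i$, because $R(\alpha)\le\abs{F_i}R(F_i\alpha)$.
Multiplication by $F_i$ preserves the measure on $\TT$.
So H\"older's inequality and \eqref{all-moments} give $\int_{\TT\setminus\mathfrak{M}}\abs{\mathcal{F}}\lsim X^{\kappa(m)}$.

\emph{The major arcs.}
The set $\mathfrak{M}$ is the disjoint union, over reduced fractions $a/q\in\TT$, of the arcs $\{a/q+z/X^3:q(1+\abs{z})\le Z\}$.
On such an arc, apply Poisson summation modulo $q$ to $\mathcal{F}$.
The derivatives of order $j$ of $w(\bm{x})e(zF(\bm{x}))$ are $O_j((1+\abs{z})^j)$, and $X/q\ge X^\delta(1+\abs{z})$.
So the nonzero frequencies are negligible, by repeated integration by parts. Thus
\[
\int_{\mathfrak{M}}\mathcal{F}=X^{m-3}\sum_{q\ge1}A(q)\int_{q(1+\abs{z})\le Z}J(z)\,dz+O(1),
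\]
where
\[
A(q):=q^{-m}\sideset{}{^*}\sum_{a\bmod q}\,\sum_{\bm{x}\bmod q}e(aF(\bm{x})/q),\qquad
J(z):=\int_{\RR^m}w(\bm{x})e(zF(\bm{x}))\,d\bm{x}.
\]
By (C), $A(q)\ll q^{1-m/3}$.
Integrating by parts once in each variable, using $\int_0^xe(zy^3)\,dy\ll\abs{z}^{-1/3}$, gives $J(z)\ll(1+\abs{z})^{-m/3}$.
Substitute $r=q(1+\abs{z})$ and note that $q\le r$.
For any interval $I\subseteq[1,\infty)$, we get
\[
\sum_{q\ge1}\abs{A(q)}\int_{q(1+\abs{z})\in I}\abs{J(z)}\,dz\ll\int_Ir^{1-m/3}\,dr.
\]
If $m\ge7$, take $I=(Z,\infty)$ and $\mathfrak{c}(F,w):=\sum_qA(q)\int_\RR J$.
If $m\le6$, take $I=[1,Z]$ and $\mathfrak{c}(F,w):=0$.
In both cases,
\[
\int_{\mathfrak{M}}\mathcal{F}-\mathfrak{c}(F,w)X^{m-3}\lsim X^{2m/3-1}\le X^{\kappa(m)}.
\]
The theorem follows on choosing $\delta$ small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $w\ge0$ with $w=1$ on $[-1,1]^m$, so that $N_F(X)\le N_{F,w}(X)$.
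For $m\le7$ we have $m-3\le2(m-1)/3=\kappa(m)$.
Now apply Theorem~\ref{thm:general}.
\end{proof}

\begin{remark}\label{rem:limit}
The diagonal term in \eqref{separated} is $PX$, and square-root cancellation in $\Psi_{g,t}$ gives $X^{3/2}P^{-1/2}$ for the other terms.
The larger of the two is at least $X^{4/3}$, whatever the value of $P$.
So better bounds for quadratic $L$-functions would not by themselves take this argument below the exponent $10/3$.
For that one would have to exploit cancellation between different values of $g$.
\end{remark}

\end{document}
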